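# Hermitian-Yang-Mills flow along curves and the conjecture of Griffiths on jet towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** An ample vector bundle need not carry a Griffiths positive Hermitian metric. We prove that positivity is restored when the metric may depend on finitely many derivatives of the curve along which curvature is measured. Precisely, pull the bundle back to the space of $k$-jets of curves, with $k$ large, and twist it by an arbitrarily small power of the tautological line bundle. It is then positive along the canonical distribution, even in the Nakano and dual Nakano senses. The curvature bound can be taken arbitrarily close to the algebraic one, so this property characterizes ampleness in every dimension and rank. In general the twist cannot be removed and the order cannot be bounded. The proof runs the Hermitian-Yang-Mills flow on all curves at once.

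**Keywords.** Ample vector bundle, Griffiths positivity, Nakano positivity, Donaldson heat flow, Semple tower, Finsler metric.

**MSC Classification 2020.** 32L05, 32J25, 53C07, 58A20

## 1. Introduction

Let $E$ be a holomorphic vector bundle of rank $r$ on a projective manifold $X$ of dimension $n\ge2$. We fix a Hermitian metric $h_0$ on $E$ and an ample line bundle $A$ with curvature form $\omega>0$. In an orthonormal frame, the coefficients $c_{jk\lambda\mu}$ of a curvature tensor $\Theta_{E,h}$ define two Hermitian forms
$$\sum c_{jk\lambda\mu}v_{j\lambda}\bar v_{k\mu},\qquad \sum c_{jk\mu\lambda}v_{j\lambda}\bar v_{k\mu}.\tag{1.1}$$
The tensor is *Nakano positive* if the first is positive definite, and *dual Nakano positive* if the second is. It is *Griffiths positive* if the first is positive on non zero decomposable tensors. We use the same terms after restriction to a subbundle of the tangent bundle.

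On the algebraic side, put
$$\tau(E)=\inf\frac{\deg Q}{\deg f^*A},\tag{1.2}$$
where $f:C\to X$ runs over non constant maps from compact Riemann surfaces and $Q$ over quotient line bundles of $f^*E$. By Kleiman's theorem, $\mathcal O_{\mathbb P(E)}(1)-\delta A$ is ample exactly when $\delta<\tau(E)$. In particular $E$ is ample if and only if $\tau(E)>0$.

Griffiths [Gri69] conjectured that ample bundles admit Griffiths positive metrics. This is true over curves [Ume73], [CaF90]. Demailly [Dem21] proposed to reach higher dimensions through equations of Hermitian-Yang-Mills type, and asked whether ampleness might even imply dual Nakano positivity. The conjecture has since been disproved, already in rank two on surfaces [DuX26a], [OAI26]. Positively curved Finsler metrics on $E$ need not exist either [LiW26]. The problem behind the conjecture remains.

**1.3. Basic question.** *Which positivity property of a Hermitian metric on $E$ is equivalent to ampleness?*

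Griffiths curvature is measured along one curve at a time. We answer the question by letting the metric depend on the first $k$ derivatives of that curve.

Let $\pi_k:J_k\to X$ be the manifold of $k$-jets of germs of smooth unparametrized curves. Thus $J_1$ is the bundle of tangent lines, and $J_k$ is the regular part of the Semple tower $X_k$ of [Dem97]. Let $(x,y)\in\mathbb C\times\mathbb C^{n-1}$ be local coordinates in which the germs are graphs $y=y(x)$. Then $x$ and $a_j=y^{(j)}(x)/j!$, $0\le j\le k$, are coordinates on $J_k$. We measure the size of a jet by
$$\rho_k=\max\Big(1,\ \max_{2\le j\le k}|a_j|^{1/(j-1)}\Big),\tag{1.4}$$
computed in a fixed finite atlas with bounded slopes (see §3).

An immersed curve $f:C\to X$ lifts to $f_{[k]}:C\to J_k$. The tangent vectors of all such lifts span a subbundle $V_k\subset T_{J_k}$ of rank $n$. Let $\vartheta$ be the curvature form of $\mathcal O_{J_1}(1)$ for the metric induced by $\omega$. Along a lift, $\vartheta$ is the curvature $\Theta_{K_C}=i\partial\bar\partial\log|f'|^2$ of the canonical bundle.

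**1.5. Theorem.** *Let $\delta<\tau(E)$. There is a constant $M$ such that, for every sufficiently small $\eta>0$, one can find an integer $k$ and a smooth Hermitian metric $h$ on $\pi_k^*E$ satisfying:*

*(a) $M^{-1}\rho_k^{-\eta/2}\,h_0\le h\le M\,h_0$;*

*(b) the tensor $\Theta_{\pi_k^*E,h}+(\eta\vartheta-\delta\omega)\otimes\mathrm{Id}$ is Nakano positive and dual Nakano positive on $V_k$.*

*Conversely, suppose that for arbitrarily small $\eta>0$ there are $k$, $M$, $h$ satisfying (a), with the tensor in (b) Griffiths semipositive on $V_k$. Then $\delta\le\tau(E)$. In particular, $E$ is ample if and only if such metrics exist for some fixed $\delta>0$.*

Griffiths semipositivity on $V_k$ means that every immersed curve, compact or not, satisfies
$$\Theta_{f^*E,\,h\circ f_{[k]}}+\eta\,\Theta_{K_C}\otimes\mathrm{Id}\ \ge\ \delta\,f^*\omega\otimes\mathrm{Id}.\tag{1.6}$$
So one local formula of finite order gives positive metrics on all curves simultaneously. The next result shows that the twist and the unbounded order account for the failure of the original conjecture.

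**1.7. Theorem.** *A metric satisfying (a) and (1.6) with $\eta=0$ is the pull-back of a metric on $X$ with Griffiths curvature at least $\delta\omega$.*

*If (a) and (1.6) can be achieved for a sequence $\eta\to0$ with $k$ and $M$ fixed, then $E$ has a measurable metric, comparable to $h_0$, with Griffiths curvature at least $\delta\omega$ in the sense of distributions.*

*For the ample bundle of [DuX26a] and $0\le\delta<\tau(E)$, the order in Theorem 1.5 must tend to infinity as $\eta\to0$.*

Restricting to the jets of a foliation produces ordinary metrics on $X$.

**1.8. Corollary.** *Let $\mathcal F$ be a holomorphic foliation by curves on $X$ with finitely many singular points, and let $\delta<\tau(E)$. Then $E$ has a smooth Hermitian metric whose curvature is at least $\delta\omega\otimes\mathrm{Id}$ along the leaves, and in every direction near the singular points.*

A general section of $T_X\otimes A^N$, $N\gg0$, defines such a foliation. Hence ample bundles are uniformly RC-positive in the sense of [Yan20].

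Earlier general converses change the bundle or take a trace. Kobayashi [Kob75] characterizes ampleness by Finsler metrics on $E^*$. Berndtsson [Ber09] obtains Nakano positivity of $S^mE\otimes\det E$. Li, Zhang and Zhang [LZZ21] obtain positive mean curvature. Analytic proofs of the conjecture over a fixed curve appear in [Mur25] and [XYY26].

Several of our tools are borrowed. Comparison principles for the flow go back to Donaldson and are developed in [XYY26]. Comparing Yang-Mills metrics with plurisubharmonic norms is in the spirit of [CoS93]. Our separation argument follows the pattern of Sullivan [Sul76]. The linearity of the curvature condition on $E^*$, which makes that argument available, is also exploited in [DuX26a] and [DuX26b].

Section 2 constructs canonical positive metrics along all curves, with bounds independent of the curve. Section 3 makes them depend on finitely many derivatives as long as $\rho_k$ stays bounded. Section 4 treats large jets and proves Theorem 1.5. Section 5 contains the remaining proofs.

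## 2. The Hermitian-Yang-Mills flow along curves

We work on $G=E^*$, with reference metric $H_0=h_0^*$, and write $H(e)$ for the squared norm of a vector $e$. A *curve* is a holomorphic immersion $f$ of a Riemann surface into $X$. In a local coordinate $t$ we put $f^*\omega=|f'|^2\,i\,dt\wedge d\bar t$.

Let $H$ be a Hermitian form on $f^*G$, written $H(s)=s^\dagger Hs$ in a holomorphic frame. For a holomorphic section $s$, the function $H(s)_{t\bar t}$ is the value on $(s,s')$ of the Hermitian matrix
$$\mathcal M(H)=\begin{pmatrix}H_{t\bar t}&H_{\bar t}\\ H_t&H\end{pmatrix}.\tag{2.1}$$
We write $\kappa(H)\ge N$ when $\mathcal M(H)\ge N\oplus0$. This makes sense for distributions, and such inequalities can be added, integrated and passed to weak limits. We abbreviate $\kappa(H)\ge\delta|f'|^2H+N$ to $\kappa_\delta(H)\ge N$.

If $H$ is smooth and positive definite, with Chern connection $\nabla$, these are inequalities for the form $\kappa(H)=H_{t\bar t}-H_{\bar t}H^{-1}H_t$, and
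$$H(s)_{t\bar t}=H(\nabla s)+\kappa(H)(s),\qquad (\log H(s))_{t\bar t}\ge\frac{\kappa(H)(s)}{H(s)}.\tag{2.2}$$
The second relation is an equality at points where $\nabla s=0$. The dual metric on $f^*E$ has curvature at least $\delta f^*\omega$ exactly when $\kappa_\delta(H)\ge0$. For smooth real functions $\phi$ and $\theta$ one has
$$\kappa(e^\phi H)=e^\phi\big(\kappa(H)+\phi_{t\bar t}H\big),\qquad \kappa(\theta^2H)\ge\theta^2\kappa(H)-2\big(|\theta\theta_{t\bar t}|+|\theta_t|^2\big)H.\tag{2.3}$$

Fix $\delta<\delta_0<\tau(E)$. Since $\mathcal O_{\mathbb P(E)}(1)-\delta_0A$ is ample, there is a Finsler metric $F$ on $G$, smooth off the zero section, with $F(\lambda e)=|\lambda|^2F(e)$ and
$$c_0H_0\le F\le H_0,\qquad(\log F(s))_{t\bar t}\ge\delta_0|f'|^2.\tag{2.4}$$
Here $c_0>0$, and the last inequality holds for all curves and all non vanishing holomorphic sections. Choose $B\ge|\delta_0|$ such that $\pm\kappa(H_0)\le B|f'|^2H_0$ along all curves.

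Let $\Omega$ be a compact Riemann surface or the closed unit disc $\bar\Delta$, and let $f:\Omega\to X$ be a curve. In the second case, $f$ is assumed to be defined near $\bar\Delta$. Put $\Gamma=(\Omega\times\{0\})\cup(\partial\Omega\times[0,\infty))$ and consider the equation
$$|f'|^2(\partial_\sigma H+BH)=\kappa(H),\qquad H=H_0\ \text{ on }\Gamma.\tag{2.5}$$
For $B=0$ this is Donaldson's heat flow for the metric $f^*\omega$. The constant $B$ is inserted by multiplying $H$ by the exponential of a solution of a linear heat equation. By [Don85], [Sim88, §6] and [Don92, §2], equation (2.5) has a solution $H_\sigma$ for all $\sigma\ge0$. It is continuous, smooth for $\sigma>0$, and smooth up to $\sigma=0$ when $\partial\Omega$ is empty.

**2.6. Lemma.** *Let $H$ be a family of Hermitian metrics and $\Phi$ a family of Finsler metrics on $f^*G$. Assume they are continuous on $\Omega\times[0,T]$, smooth off $\Gamma$, and satisfy*
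$$|f'|^2(\partial_\sigma H+BH)\ge\kappa(H),\qquad |f'|^2\big(\partial_\sigma\log\Phi(s)+B\big)\le(\log\Phi(s))_{t\bar t}$$
*for all non vanishing local holomorphic sections $s$. If $\Phi\le H$ on $\Gamma$, then $\Phi\le H$ everywhere.*

*Proof.* Otherwise, for small $\varepsilon>0$, the function $\log(\Phi/H)-\varepsilon\sigma$ has a positive maximum at a vector $e\ne0$ over a point outside $\Gamma$. Take $s$ through $e$ with $\nabla s=0$ at that point. There we get
$$(\log\Phi(s))_{t\bar t}\le\frac{\kappa(H)(e)}{H(e)}\le|f'|^2(\partial_\sigma\log H(e)+B)\le|f'|^2(\partial_\sigma\log\Phi(e)-\varepsilon+B),$$
a contradiction. ∎

By (2.2), a Hermitian subsolution of (2.5) is an admissible $\Phi$. Now $H_0$ is a supersolution, while $e^{-2B\sigma}H_0$ and $e^{(\delta_0-B)\sigma}F$ are subsolutions. In particular $e^{-2B\varepsilon}H_0\le H_\varepsilon\le H_0$. Comparing solutions once more gives $e^{-2B\varepsilon}H_\sigma\le H_{\sigma+\varepsilon}\le H_\sigma$, that is, $-2BH\le\partial_\sigma H\le0$. We conclude that
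$$c_0e^{(\delta_0-B)\sigma}H_0\le H_\sigma\le H_0,\qquad\pm\kappa(H_\sigma)\le B|f'|^2H_\sigma.\tag{2.7}$$

We use a time average of the flow. Choose $T\ge1$ with $c_0e^{(\delta_0-\delta)T}\ge1$ and set
$$\overline H{}^f=\int_0^Te^{(B-\delta)\sigma}H_\sigma\,d\sigma.\tag{2.8}$$

**2.9. Theorem.** *There is a constant $M_0$, independent of $\Omega$ and $f$, such that $M_0^{-1}H_0\le\overline H{}^f\le M_0H_0$ and $\kappa_\delta(\overline H{}^f)\ge0$.*

*Proof.* The bounds follow from (2.7). Equation (2.5) can be written
$$\kappa_\delta\big(e^{(B-\delta)\sigma}H_\sigma\big)=|f'|^2\,\partial_\sigma\big(e^{(B-\delta)\sigma}H_\sigma\big).$$
Integrating the corresponding matrix inequalities gives
$$\kappa_\delta(\overline H{}^f)\ge|f'|^2\big(e^{(B-\delta)T}H_T-H_0\big).$$
The right hand side is non negative by (2.7) and the choice of $T$. ∎

Nothing so far uses $n\ge2$. Taking $X=\Omega$ therefore reproves the conjecture over curves. What matters below is that $M_0$ does not depend on the curve.

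Let $J_\infty=\varprojlim J_k$ be the space of formal smooth curve germs. Its convergent points are the germs of smooth analytic curves.

**2.10. Proposition.** *One can attach to every convergent germ $p$ a Hermitian form $\mathbf H(p)$ on the fibre of $G$ at its base point, so that:*

*(a) $M_0^{-1}H_0\le\mathbf H\le M_0H_0$, and $\kappa_\delta(\mathbf H)\ge0$ along every curve;*

*(b) for graphs of uniformly bounded slope over a disc $D$, contained in a compact part of a coordinate patch where $G$ is trivialized, the matrices of $\mathbf H$ are uniformly bounded in $C^{1,1/2}$ on compact subsets of $D$;*

*(c) $\mathbf H$ is Borel measurable.*

*Proof.* Define $\mathbf H(p)(e)$ as the infimum of $\overline H{}^f(0)(e)$ over all curves $f:\bar\Delta\to X$ whose germ at $0$ is $p$. If $g:\bar\Delta\to\Omega$ is a holomorphic immersion, Lemma 2.6 gives the monotonicity
$$g^*\overline H{}^f\le\overline H{}^{f\circ g}.$$

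Analytic continuation of $p$ through smooth germs defines a Riemann surface immersed in $X$. Let $S$ be its universal cover. Every disc occurring in the infimum lifts to $S$, with compact image. If $S$ is a disc or a plane, monotonicity shows that $\mathbf H$ on $S$ is the decreasing limit of the metrics (2.8) of an exhaustion by closed discs.

Suppose $S=\mathbb P^1$, and let $H_\sigma$ be the flow on the sphere. Its average is a lower bound for $\mathbf H$. On the disc $|t|\le R$, consider
$$e^{\lambda(\log(1+|t|^2)+C\sigma)}H_\sigma,\qquad\lambda=\frac{2BT}{\log(1+R^2)}.$$
For $C$ large, independent of $R$, this is a supersolution. It dominates $H_0$ on $\Gamma$ for $\sigma\le T$. Letting $R\to\infty$, and moving the point at infinity if necessary, we see that $\mathbf H$ equals the average of $H_\sigma$.

In all cases $\mathbf H$ is Hermitian, and (a) follows from Theorem 2.9.

For (b), use [BaS94, Proposition 1]. It states that bounds on $H$, $H^{-1}$ and the contraction of $\bar\partial(H^{-1}\partial H)$ give interior $C^{1,\alpha}$ bounds on $H$ for every $\alpha<1$. By (2.7) this applies uniformly to the metrics $H_\sigma$, $0<\sigma\le T$. The bounds pass to averages and limits.

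For (c), we first check that $\overline H{}^f(0)$ is continuous in $f$. Suppose $f_\nu\to f$ uniformly near $\bar\Delta$. A holomorphic frame of $f^*G$ extends to a Stein neighbourhood of the graph of $f$ [Siu76], and so gives frames of the $f_\nu^*G$. In these frames the matrices of $H_0$ converge uniformly, as do the functions $|f_\nu'|^2$. By the curvature bound in (2.7), the families $e^{\pm\varepsilon(1+\sigma)}H^f_\sigma$ are super- and subsolutions for $f_\nu$ when $\nu$ is large. Lemma 2.6 gives continuity.

The set of all our discs is the union of the compact families of maps holomorphic on $|t|<1+1/m$ with $1/m\le|f'|\le m$. Hence, for every continuous section $e$ of $G$, each set $\{\mathbf H(e)<c\}$ is a countable union of compact subsets of $J_\infty$. ∎

## 3. Reduction to jets of finite order

Cover $J_1$ by finitely many open sets $U_\alpha$. We take each to be relatively compact in the set of lines on which $dx\neq0$, over a coordinate patch where $G$ has a fixed holomorphic frame. Choose smooth functions $\theta_\alpha$ with compact support in $U_\alpha$ and $\sum\theta_\alpha^2=1$.

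Let $\rho_{k,\alpha}$ be the function (1.4) over $U_\alpha$. Define $\rho_k$ as the minimum of the $\rho_{k,\alpha}$ over those $\alpha$ for which the $1$-jet lies in $\operatorname{supp}\theta_\alpha$. We allow $k=\infty$.

**3.1. Lemma.** *Over $U_\alpha\cap U_{\alpha'}$ one has $\rho_{k,\alpha'}\le C\rho_{k,\alpha}$, with $C$ independent of $k$.*

*Proof.* Represent the jet by its Taylor polynomial in the chart $\alpha$, and put $\rho=\rho_{k,\alpha}$. On the disc $|x-x_0|\le c/\rho$ the slope varies by $O(c)$. For a fixed small $c$, this piece of curve therefore contains, in the chart $\alpha'$, a graph of bounded slope over a disc of radius $c'/\rho$. Cauchy's inequalities bound the new coefficients $a_j$ by $C(\rho/c')^{j-1}$. ∎

For a parametrized germ, the chain rule shows that $(x')^{2j-1}a_j$ is a polynomial in the derivatives of $f$. Since $2j-1\le3(j-1)$ for $j\ge2$, we obtain
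$$\rho_k\le C|f'|^{-3}\tag{3.2}$$
whenever the derivatives of $f$ up to order $k$ stay bounded.

The form $\mathbf H$ depends on the whole analytic continuation of a germ, and we only know that it is measurable. We now replace it by a smooth form of finite order.

**3.3. Proposition.** *Let $\delta<\tau(E)$. There is a constant $M_1$ with the following property. For every $R\ge1$ and all sufficiently large $k$, there is a smooth Hermitian form $H$ on $\pi_k^*G$ such that*
$$M_1^{-1}H_0\le H\le M_1H_0,\qquad\kappa_\delta(H)\ge0$$
*at every point of every curve where $\rho_k\le R$.*

*Proof.* The set $K=\{\rho_\infty\le R\}\subset J_\infty$ is compact and metrizable, and consists of convergent germs. Give the $1$-jets of holomorphic sections of $G$ along a germ the norm
$$\|s\|^2=H_0(s)+|f'|^{-2}H_0(\nabla_0s),$$
where $\nabla_0$ is the Chern connection of $H_0$. Let $Z$ be the unit sphere bundle of this norm over $K$. For a smooth form $H$ of finite order,
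$$LH=|f'|^{-2}H(s)_{t\bar t}-\delta H(s)$$
is a continuous function on $Z$.

It suffices to find $H$ of some order $k_0$, satisfying the two bounds on $K$, with $LH>0$ on $Z$. Indeed, $LH$ involves only jets of order $k_0+1$. Moreover, every $k$-jet with $\rho_k\le R$ extends to a point of $K$ by adding zero coefficients.

*Step 1: a strict measurable solution.* Take $\mathbf H$ from Proposition 2.10 for some $\delta'\in(\delta,\tau(E))$, and put $\mathbf H'=\mathbf H+\varepsilon_0H_0$. If $\varepsilon_0(B+|\delta|+1)\le(\delta'-\delta)/M_0$, then (2.2) gives
$$L\mathbf H'\ge\varepsilon_0\|s\|^2\tag{3.4}$$
along every curve, as a matrix inequality of distributions.

*Step 2: smoothing along the curves.* Choose $\ell>0$ very small compared with $1/R$. By Lemma 3.1, a germ $p\in K$ over $U_\alpha$ is a graph of bounded slope over $|x-x(p)|\le8\ell$. It stays in a fixed compact part of the coordinate patch.

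Take a finite smooth partition of unity $(\psi_i)$ on $J_1$, each $\psi_i$ being supported in one chart and in a set $|x-x_i|<\ell$. The germs of $K$ over $\operatorname{supp}\psi_i$ define a compact set $Y_i$ of holomorphic functions on $|x-x_i|\le4\ell$.

For $y\in Y_i$, let $P_{i,y}(x)$ be the convolution in $x$ of the matrix of $\mathbf H'$ along the graph of $y$ with a fixed smooth mollifier of small support. By Proposition 2.10, $y\mapsto P_{i,y}$ is a Borel map into $C^2(\{|x-x_i|\le2\ell\})$ with relatively compact image. As the support of the mollifier shrinks, $P_{i,y}$ converges to $\mathbf H'$ in $C^1$, uniformly in $y$.

The operator (2.1) has constant coefficients, and the other terms of (3.4) are equicontinuous. Hence $LP_i\ge\varepsilon_0-o(1)$ on $Z$ over $\operatorname{supp}\psi_i$, where $y$ is kept fixed when differentiating.

The difference $L(\sum\psi_iP_i)-\sum\psi_iLP_i$ consists of terms involving a derivative of $\psi_i$ and at most one derivative of $P_i$. Since $\sum\psi_i=1$, we may replace $P_i$ by $P_i-\mathbf H'$ in these terms, so they tend uniformly to zero. We can thus fix the mollifier so that
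$$L\Big(\sum\psi_iP_i\Big)\ge\varepsilon_0/2\quad\text{on }Z.\tag{3.5}$$
In our finitely many frames, the matrices $H_0$ and $P_{i,y}$ are bounded above and below independently of $R$. Choose $M_1$, independent of $R$, so that $M_1^{-1}H_0\le P_{i,y}\le M_1H_0$ throughout the relevant patch, for all $i$ and $y$.

*Step 3: separation.* Let $\mathcal C$ be the convex set of smooth forms of finite order that satisfy the two bounds on $K$. Suppose that no $H\in\mathcal C$ has $LH>0$. By the Hahn-Banach theorem there is a probability measure $\nu$ on $Z$ with
$$\int LH\,d\nu\le0\qquad\text{for all }H\in\mathcal C.$$

Let $\nu_i$ be the measure induced by $\nu$ on $Y_i$. Approximate $y\mapsto P_{i,y}$ uniformly by a Borel map with finitely many values $P_{i,y_l}$. Replace its level sets by compact subsets of almost the same $\nu_i$-measure. These disjoint compact sets are separated by a finite list $c(y)$ of Taylor coefficients of $y$ at $x_i$. Consequently $P_{i,y}$ can be approximated in $L^1(\nu_i;C^2)$ by
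$$\sum_l\lambda_{i,l}(c(y))\,P_{i,y_l},$$
where $(\lambda_{i,l})_l$ is a smooth partition of unity on the space of such lists.

Finally, replace $c(y)$ by the list $c^{(N)}(p)$ of corresponding coefficients of the polynomial
$$\zeta\longmapsto\sum_{j\le N}a_j(p)\,(\zeta-x(p))^j.$$
This list is a holomorphic function of the $N$-jet of $p$. When $p$ moves along its curve, the derivative of the polynomial with respect to $x(p)$ is
$$(N+1)\,a_{N+1}(p)\,(\zeta-x(p))^N.$$
It tends uniformly to zero for $p\in K$ and $|\zeta-x_i|\le\ell$. Hence $c^{(N)}\to c$ uniformly, and the derivatives $\partial_t$, $\partial_{\bar t}$, $\partial_t\partial_{\bar t}$ of $\lambda_{i,l}(c^{(N)})$ tend uniformly to zero.

The forms
$$H=\sum_{i,l}\psi_i\,\lambda_{i,l}(c^{(N)})\,P_{i,y_l}(x)$$
belong to $\mathcal C$. By construction, $\int LH\,d\nu$ can be made arbitrarily close to $\int L(\sum\psi_iP_i)\,d\nu$. This contradicts (3.5). ∎

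## 4. A barrier for large jets, and proof of the main theorem

In this section $k\ge2$, and *all constants are independent of $k$*. Fix a Hermitian metric on $J_1$ and put $\beta=|f_{[1]}'|^2$. In our charts, $\beta$ is comparable to $(1+|a_2|^2)|x'|^2$. Since $\vartheta$ is positive on the fibres of $J_1\to X$,
$$(\log|f'|^2)_{t\bar t}\ge c\beta-C|f'|^2.\tag{4.1}$$

Over $U_\alpha$, define a smooth function $\xi=\xi_\alpha\ge0$ on $J_k$ implicitly by
$$e^{-\xi}+\sum_{j=2}^k|a_j|^2e^{-(j-1)\xi}=1.\tag{4.2}$$
Then $\rho_{k,\alpha}^2\le e^\xi\le3\rho_{k,\alpha}^2$. Write each term of (4.2) as $b=|a|^2e^{-m\xi}$, the first one having $a=1$ and $m=1$. Put $S_1=\sum mb$ and $S_2=\sum m^2b$, so that $1\le S_1\le S_2$. Differentiating (4.2) along any holomorphic disc in $J_k$ gives
$$S_1\,\xi_{t\bar t}=\sum e^{-m\xi}\,|a'-m\xi_ta|^2.$$
Thus $\xi$ is plurisubharmonic. It is strictly so on the fibres of $J_k\to J_1$: if the right hand side vanishes, its first term forces $\xi_t=0$, and then all the $a_j'$ vanish.

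On the lift of a curve, take $t=x$, so that $a_j'=(j+1)a_{j+1}$. Then
$$e^\xi S_2-|a_2|^2-1\le\sum_{j=2}^ke^{-(j-1)\xi}|a_j'|^2\le2S_1\xi_{t\bar t}+2S_2|\xi_t|^2.$$
Dividing by $S_2$, we obtain in any parameter
$$\xi_{t\bar t}+|\xi_t|^2\ge c\,e^\xi|f'|^2-C\beta.\tag{4.3}$$

We glue these functions, as in [Dem92], by putting
$$w=w_k=\log\sum\theta_\alpha^2e^{\xi_\alpha}\ge0.$$
By Lemma 3.1, the differences $w-\xi_\alpha$ and $w-2\log\rho_k$ are bounded. Set
$$\chi(w)=w-\log(2+w).$$

**4.4. Lemma.** *There are constants $C_1$ and $\gamma\in(0,1/4]$ such that the quantities*
$$\Lambda=w_{t\bar t}+|w_t|^2+C_1\beta,\qquad u=\log|f'|^2+\gamma\chi(w)$$
*satisfy, along every curve,*
$$\Lambda\ge c\,e^w|f'|^2,\qquad|w_{t\bar t}|+|w_t|^2\le C\Lambda,\qquad u_{t\bar t}\ge\gamma(2+w)^{-2}\Lambda-C|f'|^2.$$
*Moreover, $\chi(w)$ is strictly plurisubharmonic on the fibres of $J_k\to J_1$.*

*Proof.* Where $\theta_\alpha\ne0$, put $\varphi_\alpha=\xi_\alpha+\log\theta_\alpha^2$ and $q_\alpha=e^{\varphi_\alpha-w}$. Then $\sum q_\alpha=1$ and $q_\alpha\le C\theta_\alpha^2$. An index with $\theta_\alpha=0$ contributes non negatively to $(e^w)_{t\bar t}$ and contributes nothing to $(e^w)_t$. Hence
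$$w_{t\bar t}\ge\sum q_\alpha(\varphi_\alpha)_{t\bar t},\qquad w_{t\bar t}+|w_t|^2\ge\sum q_\alpha\big((\varphi_\alpha)_{t\bar t}+|(\varphi_\alpha)_t|^2\big).$$
The cut-off functions satisfy
$$\theta_\alpha^2\big(|(\log\theta_\alpha^2)_{t\bar t}|+|(\log\theta_\alpha^2)_t|^2\big)\le C\beta.$$
Together with (4.3), this yields
$$w_{t\bar t}\ge-C\beta,\qquad w_{t\bar t}+|w_t|^2\ge c\,e^w|f'|^2-C\beta.$$
Choose $C_1$ so large that $w_{t\bar t}+C_1\beta\ge\beta$ and $\Lambda\ge c\,e^w|f'|^2$. The second assertion follows.

Since $(2+w)^{-2}=\chi''\le\chi'\le1$, we have
$$\chi(w)_{t\bar t}\ge(2+w)^{-2}\Lambda-C_1\beta.$$
For small $\gamma$, the term $\gamma C_1\beta$ is absorbed by (4.1). The last assertion holds because the $\theta_\alpha$ are constant on the fibres in question. ∎

*Proof of Theorem 1.5.* Fix $\delta<\delta_1<\delta_2<\tau(E)$ and put $d=(\delta_2-\delta_1)/2$. Let $M_1$ be the constant of Proposition 3.3 for $\delta_2$. By (4.1), for all small $\eta\in(0,1]$,
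$$\eta(\log|f'|^2)_{t\bar t}\ge-d|f'|^2.$$
We first construct $H=h^*$ with $\kappa_{\delta_1}(|f'|^{2\eta}H)\ge0$. This is (1.6) with $\delta_1$ in place of $\delta$.

Let $\theta_0:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For parameters $\varepsilon$ and $m$ to be chosen, put $\theta=\theta_0(w-m)$ and
$$H=\theta^2\widetilde H+\varepsilon\,e^{\eta\gamma\chi(w)}H_0.$$
Here $\widetilde H$ is given by Proposition 3.3 for $\delta_2$, with $R$ so large that $w\le m+1$ implies $\rho_k\le R$.

By (2.3) and Lemma 4.4, the two terms satisfy
$$\kappa_{\delta_1}\big(|f'|^{2\eta}\theta^2\widetilde H\big)\ge|f'|^{2\eta}\Big(\frac d{M_1}\theta^2|f'|^2-C_2\Lambda\,\mathbf 1_{\{m\le w\le m+1\}}\Big)H_0,\tag{4.5}$$
$$\kappa_{\delta_1}\big(\varepsilon e^{\eta u}H_0\big)\ge|f'|^{2\eta}\,\varepsilon e^{\eta\gamma\chi(w)}\Big(\frac{\eta\gamma\Lambda}{(2+w)^2}-C_3|f'|^2\Big)H_0.\tag{4.6}$$
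The constants $C_2\ge1$ and $C_3$ do not depend on $\varepsilon$, $m$ or $k$. We now make four choices, in this order.

1. Since $\Lambda\ge c\,e^w|f'|^2$, there is $m_0$ such that, for $w\ge m_0$, the bracket in (4.6) is at least $\frac12\eta\gamma(2+w)^{-2}\Lambda$.
2. Choose $\varepsilon\in(0,1]$ with $\varepsilon C_3e^{\eta\gamma m_0}\le d/M_1$.
3. Choose $m\ge m_0$ such that $\frac12\varepsilon\eta\gamma\,e^{\eta\gamma\chi(w)}(2+w)^{-2}\ge C_2$ for all $w\ge m$.
4. Choose $R$, then $k$ and $\widetilde H$.

The sum of the right hand sides of (4.5) and (4.6) is then non negative in each of the ranges $w\le m_0$, $m_0\le w\le m$ and $w\ge m$. This is the required inequality.

The third choice also gives $\varepsilon e^{\eta\gamma\chi(w)}\ge1$ for $w\ge m$. Since $e^{\gamma w}\le C\rho_k^{1/2}$, we obtain
$$M_1^{-1}H_0\le H\le C\rho_k^{\eta/2}H_0,$$
with $C$ independent of $\eta$.

To get (b), pass to $J_{k+1}$ and replace $H$ by $e^{\eta\gamma\chi(w_{k+1})}H$. This metric satisfies (a) with $2\eta$ in place of $\eta$. The corresponding tensor in (b) is the sum of
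$$\Theta_{\pi_k^*E,h}+(\eta\vartheta-\delta_1\omega)\otimes\mathrm{Id}\qquad\text{and}\qquad\Big(\eta\big(\vartheta+\gamma\,i\partial\bar\partial\chi(w_{k+1})\big)+(\delta_1-\delta)\omega\Big)\otimes\mathrm{Id}.$$

The first tensor is pulled back from $J_k$. At each point, $V_{k+1}$ projects onto a single line of $V_k$, namely the tangent line of the lifted curve. On $V_{k+1}$, this tensor is therefore $i\,dx\wedge d\bar x$ times a semipositive endomorphism. So it is semipositive in both the Nakano and the dual Nakano sense.

The scalar form in the second tensor is positive definite on $V_{k+1}$ for small $\eta$. For vectors tangent to lifts, this follows from the lower bound on $u_{t\bar t}$. The remaining vectors are tangent to the fibres of $J_{k+1}\to J_k$, and for these it follows from the last assertion of Lemma 4.4. This proves (b), after renaming $2\eta$ and $k+1$.

For the converse, let $f:C\to X$ be a non constant map from a compact Riemann surface of genus $g$, and let $Q$ be a quotient line bundle of $f^*E$. For a local frame $s$ of $Q^*\subset f^*G$, consider
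$$\phi=\log\big(|f'|^{2\eta}h^*(s)\big).$$
Away from the critical points of $f$, we have $i\partial\bar\partial\phi\ge\delta f^*\omega$ by (1.6) and (2.2). Near a critical point, (a) and (3.2) give $e^\phi\le C|f'|^{\eta/2}$. So $\phi$ is bounded above there, and the inequality extends across that point.

The functions $\phi$ are the weights of a singular metric on $Q\otimes K_C^{\eta}$. Integration gives
$$\deg Q+\eta(2g-2)\ge\delta\deg f^*A.$$
Letting $\eta\to0$ yields $\tau(E)\ge\delta$. ∎

## 5. Bounded order and foliations

*Proof of Theorem 1.7.* Let $h_\nu$ be metrics of fixed order $k$, with weights $\eta_\nu\to0$ and a fixed constant $M$. The case $\eta_\nu=0$ is allowed. A subsequence of the $h_\nu^*$ converges weakly to a measurable form $H$ on $J_k$ with $M^{-1}H_0\le H\le MH_0$.

In a chart, for $b\in\mathbb C^{n-1}$, consider the vector field
$$D_b=\partial_x+a_1\partial_{a_0}+2a_2\partial_{a_1}+\cdots+ka_k\partial_{a_{k-1}}+b\,\partial_{a_k}.$$
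Its integral curves are lifts of curves of $X$. The inequality $\kappa_\delta(|f'|^{2\eta_\nu}h_\nu^*)\ge0$, with $\partial_t=D_b$, is linear in the metric. Hence $\kappa_\delta(H)\ge0$ along every $D_b$, in the sense of distributions.

Divide the upper left entry of this matrix inequality by $|b|^2$ and let $b\to\infty$ in a given direction. We find that $H(e)$ is plurisubharmonic in $a_k\in\mathbb C^{n-1}$ for each constant vector $e$. It is bounded, so it is independent of $a_k$.

Thus $H$ descends to $J_{k-1}$. It satisfies the same inequalities there, with $ka_k$ playing the role of $b$. By induction, $H$ descends to $X$ and satisfies $\kappa_\delta(H)\ge0$ in every direction. This proves the first two assertions.

The bundle of [DuX26a] is constructed so as to carry the obstruction of §2.2 of that paper. This is a smooth non negative combination of values of the Levi form of $H$ on the total space of $G$. Its integral equals $\int_X\operatorname{tr}(S\,H_0^{-1}H)\,dV$, where $S$ is negative definite.

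Split the weight by a partition of unity and mollify $H$ in holomorphic frames. This shows that the integral is non negative for every bounded measurable $H$ with $\kappa(H)\ge0$ in all directions. No such $H$ can therefore be positive definite. The third assertion now follows from the second. ∎

*Proof of Corollary 1.8.* Apply Theorem 1.5 with some $\delta'\in(\delta,\tau(E))$. Let $v$ be a local generator of $T_{\mathcal F}$, and let $\|\cdot\|$ be a smooth metric on this line bundle. Outside the singular set, put
$$H_1=\big(|v|_\omega/\|v\|\big)^{2\eta}\,h^*,$$
where $h^*$ is evaluated on the $k$-jets of the leaves. The curvature of $\|\cdot\|$ is bounded by a multiple of $\omega$. Hence, for small $\eta$,
$$\kappa_\delta(H_1)\ge\tfrac12(\delta'-\delta)|f'|^2H_1$$
along the leaves.

Let $z$ be coordinates centred at a singular point. Parametrizing the leaves by the flow of $v$, we get $H_1\le C|z|^{\eta/2}H_0$ from (a) and (3.2). Near that point, set
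$$H_2=\exp\big(C_4|z|^2+(|z|^2+\varepsilon^2)^{\eta/8}\big)H_0.$$
For $C_4$ large, along all curves and uniformly in small $\varepsilon$,
$$\kappa_\delta(H_2)\ge c\,(|z|^2+\varepsilon^2)^{\eta/8-1}|f'|^2H_0.$$

Let $\theta$ be a fixed cut-off function equal to $1$ near the singular points. Let $\theta_\varepsilon$ be a rescaled cut-off function that vanishes for $|z|\le\varepsilon$ and equals $1$ outside the balls $|z|<2\varepsilon$. Consider the smooth metric
$$H=\theta_\varepsilon^2H_1+c_1\theta^2H_2.$$
If $c_1>0$ is small, independently of $\varepsilon$, the positivity of $H_1$ absorbs the error (2.3) caused by $\theta$.

On $\varepsilon\le|z|\le2\varepsilon$, the error caused by $\theta_\varepsilon$ is $O(\varepsilon^{\eta/2-2})|f'|^2H_0$. The second term contributes at least a constant times $\varepsilon^{\eta/4-2}|f'|^2H_0$ there. For small $\varepsilon$, we thus have $\kappa_\delta(H)\ge0$ along the leaves, and along all curves in $|z|<\varepsilon$. ∎

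**5.1. Remarks.** (a) The direct part of Theorem 1.5 uses projectivity only to obtain the Finsler metric (2.4). It holds on any compact Hermitian manifold where such a metric exists for some $\delta_0>\delta$. In particular it applies to nef bundles, with any $\delta<0$.

(b) The polynomials $(x')^{2j-1}a_j$ are invariant jet differentials, hence local sections of powers of $\mathcal O_{X_k}(1)$ by [Dem97, §6]. Condition (a) therefore makes $|f'|^{2\eta}h^*$ locally bounded on the compact Semple tower $X_k$. In this language, Theorem 1.5 provides a singular metric on $\pi_k^*E\otimes\mathcal O_{X_k}(\eta)$ that is smooth and positively curved along $V_k$ over $X_k^{\rm reg}$.

(c) The separation argument of §3 gives no estimate for $k$. By Theorem 1.7, the growth of the least admissible order as $\eta\to0$ measures how far an ample bundle is from being Griffiths positive. We do not know how fast this growth can be.
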